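\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\ph}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\begin{center}
{\bf NON-DEGENERACY OF INTERLACEMENT PERCOLATION\\ ON TRANSIENT GRAPHS}
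\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $u_*$ be the critical level for percolation of the vacant set of random interlacements. We prove that $u_*>0$ on every transient graph of bounded degree. More generally, on any transient weighted graph, $u_*$ is at least a universal constant divided by the supremum of the vertex weights. The proof also shows that the critical height of the Gaussian free field is strictly positive when this supremum is finite. For bounded degrees and weights, we prove that $u_*<\infty$ as soon as the capacity of a set grows like a power larger than one of the logarithm of its size. In particular $0<u_*<\infty$ on every transient quasi-transitive graph. On $\IZ^d$ we show that $u_*=\log(2d)+o(1)$ as $d\to\infty$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Random interlacements were introduced by Sznitman in \cite{Sz10}. The main theorem of that article states that the vacant set on $\IZ^d$ does not percolate at high levels when $d\ge3$, and percolates at low levels when $d\ge7$. Here we ask what these two facts require of the underlying graph. We find that percolation at low levels only needs transience and an upper bound on the weights, and that absence of percolation at high levels follows from a very mild growth of capacities.

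Let $(V,\lambda)$ be an infinite, connected, locally finite graph without loops, with symmetric weights $\lambda_{x,y}$ which are positive exactly when $x$ and $y$ are neighbors. Put $\lambda_x=\sum_y\lambda_{x,y}$. We always assume that the walk with transition probabilities $\lambda_{x,y}/\lambda_x$ is transient. The vacant set $\cV^u$ at level $u\ge0$ consists of the vertices missed by a Poisson cloud of doubly infinite trajectories of this walk, see \cite{Sz10}, Remark 1.4, and \cite{Te09}. Its law is determined by
\begin{equation}\label{law}
\IP[\cV^u\supseteq A]=\exp\{-u\capa(A)\},\quad\text{for finite }A\subset V,
\end{equation}
where $\capa(A)$ is the capacity of $A$. The critical level is
\begin{equation}
u_*=\inf\{u\ge0;\ \text{a.s.\ all connected components of $\cV^u$ are finite}\}\in[0,\infty].
\end{equation}
The critical height $h_*$ is defined in the same way from the sets $\{\ph>h\}$, $h\in\mathbb R$, where $\ph$ is the Gaussian free field on $(V,\lambda)$. Unspecified weights are equal to $1$, except on $\IZ^d$, where we take $\lambda_{x,y}=1/(2d)$ to agree with \cite{Sz10}.

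On $\IZ^d$, Sidoravicius and Sznitman \cite{SS09} extended the positivity of $u_*$ to all $d\ge3$, R\'ath \cite{Ra15} found a short proof of non-degeneracy, and the transition is known to be sharp \cite{DGRST}. Sznitman \cite{Sz11a,Sz11b} proved that $u_*/\log d\to1$. On other graphs, Teixeira \cite{Te09} treated trees, proved finiteness for non-amenable graphs of bounded degree, and proved positivity for products with $\IZ$ of graphs satisfying a six-dimensional isoperimetric inequality. Non-degeneracy holds on non-amenable Cayley graphs \cite{TT13}. Drewitz, Pr\'evost and Rodriguez \cite{DPRgeom}, extending \cite{Sz12}, proved it under two-sided polynomial bounds on volumes and on the Green function, together with a sectional isoperimetric condition. This covers transient Cayley graphs of polynomial growth. Recently Chiarini, Liu and Nitzschner \cite{CLN26} proved it on supercritical Bernoulli clusters. As for the free field, $h_*\ge0$ on every transient graph \cite{BLM87,AS18}, and $h_*>0$ was shown on $\IZ^d$ in \cite{DPR18} and on the graphs of \cite{DPRgeom} in that article.

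Our principal result, Theorem \ref{thm:low}, involves no geometric assumption. If $\Lambda=\sup_x\lambda_x$ is finite, then
\begin{equation}\label{main1}
u_*\ge 5\cdot10^{-7}\,\Lambda^{-1}\quad\text{and}\quad h_*\ge10^{-3}\,\Lambda^{-1/2}.
\end{equation}
The order $\Lambda^{-1}$ is optimal, already for unit weights, and $u_*$ can vanish when $\Lambda=\infty$, see Remark \ref{rem:low}. In the other direction, Theorem \ref{thm:high} shows that for bounded degrees and weights,
\begin{equation}\label{main2}
u_*<\infty,\quad\text{if }\capa(A)\ge c_0(\log|A|)^{1+\delta}\text{ for some $c_0,\delta>0$ and all finite $A\neq\emptyset$.}
\end{equation}
Together these give, in Corollary \ref{cor:trans},
\begin{equation}\label{main3}
0<u_*<\infty\ \text{ and }\ 0<h_*<\infty\ \text{ on every transient quasi-transitive graph.}
\end{equation}
This includes the amenable groups of superpolynomial growth, to which the above results on Cayley graphs do not apply. It is the counterpart for interlacements of the theorem of \cite{DGRSY} on Bernoulli percolation. Some hypothesis is needed in (\ref{main2}), but we do not know the optimal one, see Remark \ref{rem:high}. Finally, in the original setting, Theorem \ref{thm:dim} sharpens the asymptotics of \cite{Sz11a,Sz11b} to
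\begin{equation}\label{main4}
\lim_{d\to\infty}\big(u_*(\IZ^d)-\log(2d)\big)=0 .
\end{equation}
The critical density of the vacant set is therefore equivalent to $1/(2d)$, as it is for Bernoulli percolation \cite{Ke90}.

Here is an outline of the proofs. For (\ref{main1}) we use neither renormalization nor duality. By a domination due to Lupu \cite{Lu16} and Zhai \cite{Zh18}, it suffices to treat the free field. We give the field a small mean $a>0$ and grow the positive cluster of a point in Lupu's edge percolation, but we stop at every vertex where the field is at most $2a$. If the cluster remains finite, the average of the field over its boundary, taken with respect to harmonic measure from infinity, should be close to $a$. This principle comes from the exploration martingale of \cite{LW18,DW20}, and we use it in a Cameron--Martin form, as in \cite{DPR23}. The field vanishes on this boundary except at the stopped vertices, so these would have to carry about half of the harmonic measure. We show that they carry much less. If one raises the field slightly at a stopped vertex, the cluster resumes its growth, but usually stops again without screening that vertex. That discrete clusters gain over Lupu's clusters is the idea behind \cite{DPR18}, and in the plane such a gain was measured by harmonic averages in \cite{DWW22}. What we add is the one-vertex comparison of Lemmas \ref{lem:raise} and \ref{lem:screen}, which holds on any graph.

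The proof of (\ref{main2}) is a union bound over dyadic families of subsets of a path, as in \cite{Ra15}. We separate the two halves of each subset by a level set of an equilibrium potential, in place of an annulus, so that no control of volume growth is needed. The same estimate gives the upper bound in (\ref{main4}). The lower bound uses the second moment method over random paths, as in \cite{CD83,BPP98}, with paths that are oriented only at a small fraction of their steps.

Section 1 fixes notation and recalls the facts we use. Section 2 contains the proof of (\ref{main2}), Section 3 those of (\ref{main1}) and (\ref{main3}), and Section 4 that of (\ref{main4}).

The letter $c$ stands for a positive constant which may vary between occurrences. It may depend on the graph in Sections 2 and 3. In Section 4 it is independent of $d$, and other dependences are displayed.

\section{Notation and preliminary facts}

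This section collects three inequalities for capacities and the comparison between the vacant set and the free field.

We write $P_x$ for the law of the walk $(X_n)_{n\ge0}$ started at $x$. Let $H_A$ and $\widetilde H_A$ be the first times $n\ge0$ and $n\ge1$ at which it is in $A$. The Green function $g(x,y)=\lambda_y^{-1}\sum_{n\ge0}P_x[X_n=y]$ is symmetric and positive definite. For finite $A$ we set
\[
e_A(x)=\lambda_xP_x[\widetilde H_A=\infty]1_A(x),\qquad \capa(A)=\sum_xe_A(x),\qquad h_A(x)=P_x[H_A<\infty].
\]
Kernels act on functions by summation, and $\ip{\cdot}{\cdot}$ is the scalar product for counting measure. We use the following standard facts, see \cite{Wo00,Te09}. One has $h_A=ge_A$, capacity is subadditive, and $\capa(\{x\})=1/g(x,x)$. Moreover $\capa(A)$ is the infimum of
\[
\cE(f)=\sum_{\{x,y\}}\lambda_{x,y}(f(x)-f(y))^2
\]
over finitely supported $f$ equal to $1$ on $A$.

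\begin{lemma}
For finite non-empty $A,A'\subset V$ and $\ve>0$,
\begin{align}
&\capa(A)\ge|A|\Big/\max_{x\in A}\sum_{y\in A}g(x,y),\label{cap1}\\
&\capa(A\cup A')\ge\capa(A)+\capa(A')-2\ip{e_{A'}}{h_A},\label{cap2}\\
&\capa(A')\le\capa(A)/\ve,\quad\text{if }h_A\ge\ve\text{ on }A'.\label{cap3}
\end{align}
\end{lemma}

\begin{proof}
If $\mu$ is supported in a finite set $S$, expanding $\ip{\mu-e_S}{g(\mu-e_S)}\ge0$ gives $\capa(S)\ge2\ip{\mu}{1}-\ip{\mu}{g\mu}$. A multiple of $1_A$ yields (\ref{cap1}), and $\mu=e_A+e_{A'}$ yields (\ref{cap2}). For (\ref{cap3}), note that $\ve\capa(A')\le\ip{e_{A'}}{h_A}=\ip{e_A}{h_{A'}}\le\capa(A)$.
\end{proof}

The free field $\ph$ on $V$ is the centered Gaussian field with covariance $g$. Given a finite $U\subset V$, we collapse $V\setminus U$ to one vertex $\star$ and put $\lambda_{x,\star}=\sum_{y\notin U}\lambda_{x,y}$ for $x\in U$. We still write $\cE$ for the energy on the finite graph $U\cup\{\star\}$. The field $\ph^U$ vanishes at $\star$ and has density proportional to $e^{-\cE(\cdot)/2}$. Its covariance is the Green function of the walk killed outside $U$, which increases to $g$ as $U\uparrow V$.

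We use the following theorem, see \cite{Zh18}, Theorem 3.1, a variant of \cite{Lu16}, Theorem 3. Start at $\star$ the continuous time walk on $U\cup\{\star\}$ with jump rates $\lambda_{x,y}$, and stop it when it has spent time $u$ at $\star$. If $\ell_x$ is the time it has spent at $x$, then
\begin{equation}\label{zhai}
\big(\sqrt{2\ell_x}\big)_{x\in U}\ \text{ is stochastically dominated by }\ \big((\ph^U_x+\sqrt{2u})^+\big)_{x\in U}.
\end{equation}

\begin{lemma}\label{lem:dom}
For $u>0$, the set $\cV^u$ stochastically dominates $\{\ph>\sqrt{2u}\}$. In particular $h_*\le\sqrt{2u_*}$.
\end{lemma}

\begin{proof}
By (\ref{zhai}) and the symmetry of $\ph^U$, the set $\{\ell=0\}$ dominates $\{\ph^U>\sqrt{2u}\}$. Per unit of time spent at $\star$, excursions which visit a given $A\subseteq U$ occur at rate $\sum_y\lambda_{\star,y}P_y[H_A<H_{V\setminus U}]$. This is the effective conductance between $A$ and $\star$, and it tends to $\capa(A)$ as $U\uparrow V$. By (\ref{law}) and inclusion-exclusion, the finite-dimensional laws of $\{\ell=0\}$ converge to those of $\cV^u$. Those of $\{\ph^U>\sqrt{2u}\}$ converge to those of $\{\ph>\sqrt{2u}\}$, and domination passes to the limit.
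\end{proof}

\section{No percolation at high levels}

In this section we bound $u_*$ from above in terms of the function
\[
v(t)=\sup\{|A|;\ A\subset V\text{ finite},\ \capa(A)\le t\}.
\]
The bound is stated in Proposition \ref{prop:high} with two free parameters, which will be used in Section 4.

\begin{proposition}\label{prop:high}
Assume that $\lambda_x\le1$ for all $x$ and that all degrees are at most $\Delta$. Let $n\ge1$ and $t_0>0$ be such that every set of $n$ vertices has capacity at least $t_0$. Let $0<\ve<1$ and $\ve_k=\ve(k+2)^{-2}$. Then
\begin{equation}\label{upper}
u_*\le\frac1{(1-\ve)t_0}\Big(n\log\Delta+\sum_{k\ge0}2^{-k-1}\log v(2^kn/\ve_k)\Big).
\end{equation}
\end{proposition}

\begin{proof}
We may assume that the series converges. Define
\[
N_0=\Delta^{n-1},\qquad N_{k+1}=\Delta\,v(2^kn/\ve_k)\,N_k^2,\qquad t_{k+1}=2(1-\ve_k)t_k.
\]
For each $x\in V$ and $k\ge0$ we construct a family $\cA_k(x)$ of at most $N_k$ sets such that
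\begin{enumerate}
\item[i)] each member has at most $2^kn$ points and capacity at least $t_k$,
\item[ii)] the range of every infinite self-avoiding path starting at $x$ contains a member.
\end{enumerate}
For $\cA_0(x)$ we take the ranges of the self-avoiding paths with $n$ vertices starting at $x$.

Suppose that the families of index $k$ are given. For $A\in\cA_k(x)$ let $S_A=\{h_A>\ve_k\}$, a set which contains $A$. Since $\capa(A)\le|A|\le2^kn$, applying (\ref{cap3}) to the finite subsets of $S_A$ shows that $|S_A|\le v(2^kn/\ve_k)$. Let $\cA_{k+1}(x)$ consist of the sets $A\cup A'$, where $A\in\cA_k(x)$, where $A'\in\cA_k(y)$ for some neighbor $y$ of a point of $S_A$, and where $A'\cap S_A=\emptyset$. There are at most $N_{k+1}$ such sets. By (\ref{cap2}),
\[
\capa(A\cup A')\ge\capa(A)+(1-2\ve_k)\capa(A')\ge t_{k+1},
\]
so i) holds. An infinite self-avoiding path from $x$ contains some $A\in\cA_k(x)$. After its last visit to the finite set $S_A$, it continues as an infinite self-avoiding path outside $S_A$, starting at a neighbor $y$ of $S_A$. This continuation contains some $A'\in\cA_k(y)$, and ii) follows.

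By (\ref{law}), the probability that $x$ lies in an infinite component of $\cV^u$ is at most $N_ke^{-ut_k}$. Now $t_k\ge2^k(1-\ve)t_0$, and $2^{-k}\log N_k$ is at most the bracket in (\ref{upper}). Hence $N_ke^{-ut_k}\to0$ when $u$ exceeds the right-hand side of (\ref{upper}).
\end{proof}

\begin{theorem}\label{thm:high}
Assume that the degrees and the weights are bounded, and that for some $c_0,\delta>0$,
\begin{equation}\label{hyp}
\capa(A)\ge c_0(\log|A|)^{1+\delta},\quad\text{for all finite }A\ne\emptyset.
\end{equation}
Then $u_*<\infty$ and $h_*<\infty$. For unit weights, (\ref{hyp}) holds whenever
\begin{equation}\label{hk}
\sup_{x,y}P_x[X_n=y]\le c\,n^{-\alpha/2}\quad\text{for some $\alpha>2$ and all }n\ge1.
\end{equation}
\end{theorem}

\begin{proof}
By (\ref{law}), dividing all weights by a constant multiplies $u_*$ by that constant, so we may assume $\lambda_x\le1$. We apply (\ref{upper}) with $n=2$, $\ve=\frac12$ and $t_0=c_0(\log2)^{1+\delta}$. The series converges because $\log v(t)\le(t/c_0)^{1/(1+\delta)}$. Lemma \ref{lem:dom} then gives $h_*<\infty$. Under (\ref{hk}),
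\[
\sum_{y\in A}g(x,y)\le1+\sum_{n\ge1}\min(1,c|A|n^{-\alpha/2})\le c|A|^{2/\alpha},
\]
so that $\capa(A)\ge c|A|^{1-2/\alpha}$ by (\ref{cap1}).
\end{proof}

\begin{remark}\label{rem:high}
Transience and bounded degree do not imply $u_*<\infty$. In the binary tree, replace each edge of generation $n$ by a path of length $n^2$. The resulting tree is transient. The initial segments of a ray have capacity at most $c\sum_nn^{-2}$, as one sees with test functions decreasing linearly along the adjacent paths. The whole ray is thus vacant with positive probability at every level. In this example $g(x,x)$ is unbounded. We have not been able to decide whether (\ref{hyp}) can be replaced by $\sup_xg(x,x)<\infty$. \hfill$\square$
\end{remark}

\section{Percolation at low levels}

This section proves (\ref{main1}), in Theorem \ref{thm:low}. The work lies in the following finite volume estimate. We fix
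\begin{equation}\label{const}
a=10^{-3},\qquad b=2a,\qquad\tau=10^{-1}.
\end{equation}

\begin{proposition}\label{prop:low}
Assume that $\lambda_x\le1$ for all $x\in V$. Let $U\subset V$ be finite and $o\in U$. With probability at least $a^2/(a^2+4g(o,o))$, the set $\{x\in U;\ \ph^U_x>a\}$ contains a path from $o$ to a neighbor of $\star$.
\end{proposition}

We prepare the proof with three lemmas. For $r\ge0$, let $\bP^r$ govern the field $\ph=\ph^U+r$ on $U\cup\{\star\}$. Thus $\ph_\star=r$, and $\ph$ has density $e^{-\cE(\ph)/2}$ up to a constant which does not depend on $r$.

We attach marks to the oriented edges. For $s>0$, let $m_s$ be the law of the time at which a standard Brownian motion first hits $s$, so that $\int e^{-kz^2/2}m_s(dk)=e^{-s|z|}$ for real $z$. Given $\ph$, each ordered pair of neighbors $(x,y)$ with $x\in U$ and $\ph_x>0$ independently receives a mark $\kappa_{x,y}\in(0,\infty]$, whose law on $(0,\infty)$ is
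\begin{equation}\label{mark}
\exp\{-\lambda_{x,y}\ph_x\ph_y-\tfrac12k\ph_y^2\}\;m_{\lambda_{x,y}\ph_x}(dk).
\end{equation}
The edge $(x,y)$ is \emph{closed} if its mark is finite, and \emph{open} if its mark is infinite. Hence
\begin{equation}\label{closed}
\bP^r[(x,y)\text{ is closed}\mid\ph]=\exp\{-2\lambda_{x,y}\ph_x\ph_y^+\},
\end{equation}
and $\ph$ is positive at both ends of an open edge. These are the probabilities of Lupu's edge percolation \cite{Lu16}. A finite mark encodes the first zero of the metric graph field along the edge, but we will not need this interpretation. We only use the identity
\begin{equation}\label{cancel}
e^{-\frac12\lambda_{x,y}(\ph_x-\ph_y)^2}\;e^{-\lambda_{x,y}\ph_x\ph_y-\frac12k\ph_y^2}=e^{-\frac12\lambda_{x,y}\ph_x^2}\;e^{-\frac12(\lambda_{x,y}+k)\ph_y^2}.
\end{equation}
It says that across a closed edge, $y$ sees the boundary value $0$ and an additional killing $k$.

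Let $K,B$ be disjoint subsets of $U$, and $D=U\setminus(K\cup B)$. We say that $(K,B)$ is \emph{sealed} if $\ph>0$ on $K$ and all edges from $K$ to $D\cup\{\star\}$ are closed. The \emph{data} of $(K,B)$ are the values of $\ph$ on $K\cup B$ and the marks of all edges starting in $K$. For a sealed pair we set
\[
\kappa_y=\sum_{x\in K:\,\lambda_{x,y}>0}\kappa_{x,y}\quad(y\in D\cup\{\star\}),\qquad
\cE^\kappa(\psi)=\cE(\psi)+\sum_{y\in D\cup\{\star\}}\kappa_y\psi_y^2 .
\]
Let $G$ be the inverse of the matrix $\big((\lambda_y+\kappa_y)1_{y=z}-\lambda_{y,z}\big)_{y,z\in D}$. It is the Green function of a killed walk, so it is positive definite with non-negative entries. Put $\rho(y)=\lambda_{y,\star}$ for $y\in D$. Let $f$ equal $0$ on $K\cup B$, $G\rho$ on $D$, and $1$ at $\star$. Then $0\le f\le1$. We define
\begin{equation}\label{defs}
e(x)=\sum_{y\in D\cup\{\star\}}\lambda_{x,y}f(y)\quad(x\in K\cup B),\qquad C=\cE^\kappa(f),\qquad M=\sum_{x\in B}e(x)\ph_x .
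\end{equation}
All these objects are functions of the data. Since $G^{-1}f|_D=\rho$, the bilinear form of $\cE^\kappa$ satisfies
\begin{equation}\label{green}
\cE^\kappa(\psi,f)=C\psi_\star-\sum_{x\in K\cup B}e(x)\psi_x,\quad\text{for all }\psi.
\end{equation}
The choice $\psi=1$ gives the first inequality below. The second follows by using $1-f$ as a test function for $\capa(\{o\})$:
\begin{equation}\label{Cbounds}
C\ge\sum_{x\in K}e(x),\qquad\text{and}\qquad C\ge1/g(o,o)\ \text{ if }o\in K\cup B.
\end{equation}

\begin{lemma}\label{lem:markov}
Fix $K,B$ and restrict to the event that $(K,B)$ is sealed.
\begin{enumerate}
\item[i)] Under $\bP^r$, given the data, $\ph|_D$ is Gaussian with covariance $G$ and mean $G\beta$, where $\beta(y)=\sum_{z\in B\cup\{\star\}}\lambda_{y,z}\ph_z$.
\item[ii)] The law of the data under $\bP^a$ has density $\exp\{aM-\frac12a^2C\}$ with respect to their law under $\bP^0$.
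\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi$ for the data, and let $\widehat\ph$ equal $0$ on $K$ and $\ph$ elsewhere. Apply (\ref{cancel}) to each edge from $K$ to $D\cup\{\star\}$. The remaining marks in $\xi$ have conditional laws which only involve $\ph|_{K\cup B}$. The joint law of $\ph|_D$ and $\xi$ on our event is therefore
\[
\exp\{-\tfrac12\cE^\kappa(\widehat\ph)\}\,d\ph|_D\;\sigma(d\xi),
\]
with a measure $\sigma$ that does not depend on $r$. As a function of $\ph|_D$, the exponent is $-\frac12\ip{\ph|_D}{G^{-1}\ph|_D}+\ip{\beta}{\ph|_D}$ plus a constant. This proves i).

For ii), put $\psi=\widehat\ph-rf$. This function vanishes on $K\cup\{\star\}$ and equals $\ph$ on $B$. By (\ref{green}), $\cE^\kappa(\widehat\ph)=\cE^\kappa(\psi)-2rM+r^2C$. The integral of $\exp\{-\frac12\cE^\kappa(\psi)\}$ over $\psi|_D$ does not depend on $r$, and ii) follows.
\end{proof}

We now define the stopped cluster. Let $\cK$ be the set of vertices that can be reached from $o$ by an oriented open path all of whose vertices lie in $\{z\in U;\ \ph_z>b\}$. It is empty if $\ph_o\le b$. Let $\cB$ be the set of vertices of $U\setminus\cK$ which equal $o$ or are the end of an open edge starting in $\cK$. Then $\ph\le b$ on $\cB$. Let $F$ be the event that no open edge leads from $\cK$ to $\star$. On $F$ the pair $(\cK,\cB)$ is sealed, and from now on $f,e,C,M$ refer to this pair.

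The event $F\cap\{\cK=K,\cB=B\}$ is determined by the data of $(K,B)$. Summing Lemma \ref{lem:markov} ii) over $K,B$ gives
\begin{equation}\label{CM}
\bE^a\big[\exp\{\tfrac12a^2C-aM\};F\big]=\bP^0[F]\le1.
\end{equation}
In the rest of the argument we work under $\bP=\bP^a$.

Given $x\in U$, define $\cK^x,\cB^x,F^x$ in the same way, with $\{z\in U\setminus\{x\};\ \ph_z>b\}$ in place of $\{z\in U;\ \ph_z>b\}$. In other words, we stop at $x$ whatever the value of $\ph_x$. On $\{\ph_x\le b\}$ these objects coincide with $\cK,\cB,F$. Set
\[
A_x=F^x\cap\{x\in\cB^x,\ \ph_x>0\},
\]
and on $A_x$ let $e^x$ be the quantity $e(x)$ of (\ref{defs}) for the sealed pair $(\cK^x,\cB^x)$. In the next two proofs $D,G,\rho$ refer to this last pair, and for $y\in D$ we put
\[
\mu(y)=\lambda_{x,y},\qquad\nu(y)=\sum_{z\in(\cB^x\setminus\{x\})\cup\{\star\}}\lambda_{y,z}\ph_z .
\]
On $A_x$ the values $\ph_z$ in this sum lie in $(0,b]$. Indeed, either $x=o$ and $\cB^x=\{o\}$, or $o\in\cK^x$ and each point of $\cB^x$ is the end of an open edge. The non-negative functions $\mu$ and $\nu/b$ are at most $G^{-1}1$, and so
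\begin{equation}\label{maxpr}
\ip{\mu}{G\mu}\le1,\qquad\ip{\mu}{G\nu}\le b,\qquad e^x=\lambda_{x,\star}+\ip{\mu}{G\rho}\le1 .
\end{equation}

\begin{lemma}\label{lem:raise}
For $x\in U$,
\[
\bE[e^x;\,A_x,\ \ph_x\le b]\le\tfrac1{32}\,\bE[e^x;\,A_x,\ b<\ph_x\le\tau].
\]
\end{lemma}

\begin{proof}
Fix a possible value $(K,B)$ of $(\cK^x,\cB^x)$ with $x\in B$. Condition on all the data of $(K,B)$, except $\ph_x$ and the marks of the edges ending at $x$. This determines $G,\mu,\nu$ and $e^x$. For conditioning values compatible with $A_x\cap\{\cK^x=K,\cB^x=B\}$, this event only requires in addition that $\ph_x>0$ and, if $x\ne o$, that some edge from $K$ to $x$ be open. We use (\ref{closed}) and (\ref{cancel}), and integrate over $\ph|_D$. On the event, the conditional density of $\ph_x$ at $t>0$ is then proportional to
\[
e^{-\frac12\lambda_xt^2}\cdot\exp\Big\{t\!\!\sum_{z\in K\cup B\cup\{\star\}}\!\!\lambda_{x,z}\ph_z\Big\}\cdot\Big(1-\exp\Big\{-2t\sum_{z\in K}\lambda_{x,z}\ph_z\Big\}\Big)\cdot e^{\frac12\ip{t\mu+\nu}{G(t\mu+\nu)}},
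\]
where the third factor is omitted if $x=o$. The last three factors are non-decreasing in $t$, and $\lambda_x\le1$. Thus the density multiplied by $e^{t^2/2}$ is non-decreasing. The mass of $(0,b]$ is consequently at most $be^{\tau^2/2}/(\tau-b)$ times that of $(b,\tau]$. By (\ref{const}) this ratio is less than $\frac1{32}$.
\end{proof}

When $b<\ph_x\le\tau$ the cluster continues beyond $x$. The next lemma shows that this is unlikely to reduce the weight of $x$ by much.

\begin{lemma}\label{lem:screen}
For $x\in U$,
\[
\bE[e^x;\,A_x,\ b<\ph_x\le\tau]\le4\,\bE[e(x);\,F,\ x\in\cK].
\]
\end{lemma}

\begin{proof}
Condition on the pair $(\cK^x,\cB^x)$ and its data, on the event $A_x\cap\{b<\ph_x\le\tau\}$. Write $P$ for the conditional law and $t=\ph_x$. Note that $x\in\cK$. It suffices to show that
\begin{equation}\label{goal}
P\big[F,\ e(x)\ge\tfrac12e^x\big]\ge\tfrac12 .
\end{equation}
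In this proof scalar products are taken over $D$. By Lemma \ref{lem:markov} i), under $P$ the field $\ph|_D$ has covariance $G$ and mean $G(t\mu+\nu)$. Given the field, the marks of edges starting in $D\cup\{x\}$ are still independent with the laws (\ref{mark}).

Let $R$ be the set of vertices of $D$ that can be reached from $x$ by an oriented open path staying in $D$ after its start. Here we do not stop at small values of the field. Note that $\ph>0$ on $R$. Let $\cR$ be the $\sigma$-algebra generated by $R$, $\ph|_R$ and the marks of the edges from $R\cup\{x\}$ to $D$. Define $G'$ like $G$, but on $D\setminus R$, and with the marks of the edges from $R\cup\{x\}$ added to the killing. We extend $G'$ by zero to $D\times D$. The formula
\[
\ip{\eta}{G\eta}=\sup_\psi\big\{2\ip{\eta}{\psi}-\ip{\psi}{G^{-1}\psi}\big\}
\]
and its analogue for $G'$ show that the quadratic form $\delta(\eta)=\ip{\eta}{(G-G')\eta}$ is non-negative.

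Put $q=\ip{\mu}{G\rho}$, and suppose for a moment that
\begin{equation}\label{good}
\ip{\mu}{G'\rho}\ge q/2,\quad\text{and all edges from $R\cup\{x\}$ to $\star$ are closed.}
\end{equation}
Then every open edge starting in $\cK^x\cup\{x\}\cup R$ ends in $\cK^x\cup\cB^x\cup R$. Since $\ph\le b$ on $\cB^x\setminus\{x\}$, it follows that $\cK\subseteq\cK^x\cup\{x\}\cup R$, that $\cK\cup\cB$ does not meet $D\setminus R$, and that $F$ occurs. The Green function defining $f$ thus has a larger domain and less killing than $G'$. Hence $f\ge G'\rho$ on $D$, and $e(x)\ge\lambda_{x,\star}+q/2\ge e^x/2$. So we only need to bound the probability of (\ref{good}) from below. By (\ref{closed}), it equals $E^P[Z]$, where $Z$ is the $\cR$-measurable variable
\[
Z=1\{\ip{\mu}{G'\rho}\ge q/2\}\,\exp\{-2a(t\lambda_{x,\star}+\ip{\rho}{1_R\ph})\}\in[0,1].
\]

We first estimate $Z$ under the law $Q$ obtained from $P$ by changing the mean of $\ph|_D$ to $tG\mu$, the marks being attached by the same rule. Under $Q$ the density of $\ph|_D$ is proportional to $\exp\{-\frac12\ip{\ph}{G^{-1}\ph}+t\ip{\mu}{\ph}\}$. For a given value of $R$, all edges from $R\cup\{x\}$ to $D\setminus R$ are closed, and (\ref{cancel}) removes every term of the exponent which is linear in $\ph|_{D\setminus R}$. As in Lemma \ref{lem:markov} i), under $Q$ and given $\cR$, the field on $D\setminus R$ is therefore centered Gaussian with covariance $G'$. Writing $m(\eta)=t\ip{\eta}{G\mu}$, we obtain for every function $\eta$ on $D$
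\begin{equation}\label{laplace}
E^Q[\ip{\eta}{1_R\ph}]=m(\eta),\qquad
\frac{E^Q[e^{\ip{\eta}{\ph}}\mid\cR]}{E^Q[e^{\ip{\eta}{\ph}}]}=\exp\big\{\ip{\eta}{1_R\ph}-\tfrac12\delta(\eta)-m(\eta)\big\}.
\end{equation}
The last expression has $Q$-expectation $1$. Applying this to $-\eta$ and using $\ph>0$ on $R$, we find
\begin{equation}\label{drop}
E^Q[e^{-\delta(\eta)/2}]\ge e^{-m(\eta)},\quad\text{for }\eta\ge0 .
\end{equation}

If $q=0$, the indicator in $Z$ equals $1$. If $q>0$, take $\eta=\mu+\rho/q$. Then $m(\eta)\le2t$ by (\ref{maxpr}), and
\[
\delta(\eta)\ge\delta(\mu+\rho/q)-\delta(\mu-\rho/q)=\frac4q\,\big(q-\ip{\mu}{G'\rho}\big).
\]
With (\ref{drop}) and Markov's inequality this gives
\[
Q[\ip{\mu}{G'\rho}<q/2]\le Q[\delta(\eta)>2]\le\frac{2t}{1-e^{-1}}\le4t .
\]
Moreover $t\lambda_{x,\star}+\ip{\rho}{1_R\ph}$ has $Q$-expectation $te^x\le t$, by (\ref{laplace}) and (\ref{maxpr}). Therefore $E^Q[Z]\ge1-4t-2at$.

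Finally, $dP/dQ$ is proportional to $e^{\ip{\nu}{\ph}}$. By (\ref{laplace}), its conditional expectation given $\cR$ is at least $Y=\exp\{-\frac12\delta(\nu)-m(\nu)\}$. We have $Y\le1$, and $E^Q[Y]\ge e^{-2m(\nu)}\ge1-2bt$ by (\ref{drop}) and (\ref{maxpr}). Consequently
\[
E^P[Z]\ge E^Q[YZ]\ge E^Q[Y]+E^Q[Z]-1\ge1-(4+2a+2b)\tau\ge\tfrac12 ,
\]
which proves (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
The event $F\cap\{x\in\cB,\ph_x>0\}$ coincides with $A_x\cap\{\ph_x\le b\}$, and $e(x)=e^x$ on it. Lemmas \ref{lem:raise} and \ref{lem:screen}, together with (\ref{Cbounds}), yield
\[
\bE[M^+;F]\le b\sum_{x\in U}\bE[e^x;A_x,\ \ph_x\le b]\le\frac b8\,\bE\Big[\sum_{x\in\cK}e(x);F\Big]\le\frac a4\,\bE[C;F].
\]
Since $M^+\le b|U|$, (\ref{CM}) shows that $\bE[C;F]$ is finite. Using $e^z\ge1+z$ in (\ref{CM}), and then (\ref{Cbounds}), we get
\[
1\ge\bP[F]+\frac{a^2}2\,\bE[C;F]-a\,\bE[M^+;F]\ge\bP[F]\Big(1+\frac{a^2}{4g(o,o)}\Big).
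\]
Hence $\bP[F^c]\ge a^2/(a^2+4g(o,o))$. On $F^c$ the set $\cK$ contains a path from $o$ to a neighbor of $\star$, and $\ph^U=\ph-a>a$ on $\cK$.
\end{proof}

We now return to the infinite graph, where $\ph$ denotes the centered free field.

\begin{theorem}\label{thm:low}
Let $(V,\lambda)$ be any transient weighted graph with $\Lambda=\sup_x\lambda_x<\infty$, and let $h=10^{-3}\Lambda^{-1/2}$. For each of the random sets $\{\ph>h\}$ and $\cV^{h^2/2}$, a given vertex $o$ lies in an infinite component with probability at least $h^2/(h^2+4g(o,o))$. In particular
\[
h_*\ge10^{-3}\Lambda^{-1/2}\quad\text{and}\quad u_*\ge5\cdot10^{-7}\Lambda^{-1}.
\]
\end{theorem}

\begin{proof}
Dividing the weights by $\Lambda$ multiplies $g$ by $\Lambda$ and $\ph$ by $\sqrt\Lambda$. For the claim on $\ph$ we may thus assume $\Lambda=1$ and $h=a$. Let $U$ contain the ball of radius $n+1$ around $o$. By Proposition \ref{prop:low}, with at least the stated probability, $\{\ph^U>a\}$ connects $o$ to the sphere of radius $n$. This event only involves the ball of radius $n$. We let $U\uparrow V$ and then $n\to\infty$. The claim on the vacant set follows from Lemma \ref{lem:dom}.
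\end{proof}

Recall that a graph is quasi-transitive if its automorphism group has finitely many orbits on the vertices.

\begin{corollary}\label{cor:trans}
One has $0<h_*\le\sqrt{2u_*}<\infty$ on every graph of bounded degree satisfying (\ref{hk}), and in particular on every transient quasi-transitive graph.
\end{corollary}

\begin{proof}
The first statement combines Theorems \ref{thm:high} and \ref{thm:low} with Lemma \ref{lem:dom}. A quasi-transitive graph has bounded degree. By results of Gromov, Trofimov and Varopoulos, if it is transient then it has at least cubic volume growth and satisfies (\ref{hk}) with $\alpha=3$, see Sections 5 and 14 of \cite{Wo00}.
\end{proof}

\begin{remark}\label{rem:low}
1) The order $\Lambda^{-1}$ cannot be improved. Replace each edge of $\IZ^3$ by $m$ parallel paths of length two, with unit weights, so that $\Lambda=6m$. Capacities of subsets of $\IZ^3$ are multiplied by $3m$, and hence $u_*\le u_*(\IZ^3)/(3m)$.

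2) The assumption $\Lambda<\infty$ cannot be dropped. The half-line with $\lambda_{n,n+1}=2^n$ is transient, and $\capa(\{n\})\to\infty$. By (\ref{law}), for $u>0$ almost surely no infinite interval is vacant, so $u_*=0$.

3) Theorem \ref{thm:low} applies to the infinite cluster of supercritical Bernoulli percolation on $\IZ^d$, $d\ge3$, which is transient. It makes strict the inequality $h_*\ge0$ in \cite{CLN26}, and bounds $u_*$ from below uniformly in the percolation parameter. The finiteness results of \cite{CLN26} are not covered by Theorem \ref{thm:high}. \hfill$\square$
\end{remark}

\section{The critical level in high dimension}

In this last section $V=\IZ^d$ with $\lambda_x=1$, and $d$ is large. We prove (\ref{main4}) in Theorem \ref{thm:dim}, after obtaining the lower bound in Proposition \ref{prop:dim}.

We start with two rough estimates. Let $p_n=\sup_zP_0[X_n=z]$. Let $\beta_n$ be the largest atom of a sum of $n$ independent vectors, each uniformly distributed on the canonical basis of $\IZ^q$.

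\begin{lemma}\label{lem:hk}
For $d,q\ge c$, one has $p_n\le c\,d^{-1}n^{-20}$ for $n\ge1$, and $\beta_n\le c\,q^{-2}n^{-20}$ for $n\ge2$.
\end{lemma}

\begin{proof}
Both sequences are non-increasing. We have $p_1=1/(2d)$ and $p_{2j}=P_0[X_{2j}=0]$. Pairing opposite steps gives $p_{2j}\le(j/d)^j$. Fourier inversion gives
\[
p_{2j}\le2\int_{[-\pi,\pi]^d}\exp\Big\{-\frac{2j}d\sum_{i=1}^d(1-\cos\theta_i)\Big\}\frac{d\theta}{(2\pi)^d}\le2(cd/j)^{d/2}.
\]
We use $p_n\le p_1$ for $n<200$, then $p_n\le p_{200}\le c\,d^{-100}$ for $200\le n\le d^2$, and the last bound for $n>d^2$.

Similarly $\beta_n\le n!\,q^{-n}$. The multinomial law is that of $q$ independent Poisson variables of mean $n/q$, conditioned to have sum $n$. This gives $\beta_n\le c\sqrt n\,(cq/n)^{q/2}$. We conclude with the same three ranges.
\end{proof}

\begin{proposition}\label{prop:dim}
For $\delta>0$ and $d\ge c(\delta)$, one has $u_*\ge\log(2d)-2\delta$.
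\end{proposition}

\begin{proof}
Fix an integer $k\ge4$ such that $(4k)^{1/k}\le(1-\frac2k)e^{\delta/2}$. Put $q=\lfloor d/k\rfloor$, $w=\log(2d)-\delta$ and $u=w-\delta$.

We define a random path $\gamma$ starting at $0$. If $k$ divides $i$, its $i$-th step is uniform among the first $q$ basis vectors, independently of the past. Otherwise the step is uniform among the unit vectors, of either sign, in those of the last $d-q$ coordinates which were not used in the preceding $2k$ steps. For large $d$ this leaves at least $N=2d(1-\frac2k)$ choices, and $q\le N\le4kq$.

Call the sum of the first $q$ coordinates of a point its height. Then $\gamma_n$ has height $\lfloor n/k\rfloor$. No two among $2k$ consecutive steps cancel, and $2k$ steps raise the height by $2$. It follows that
\begin{equation}\label{induced}
|\gamma_i-\gamma_j|_1\ge2\text{ if }|i-j|\ge2,\quad\text{and the range $\Gamma$ of $\gamma$ has at most $k$ points of each height.}
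\end{equation}
Given any past, the probability that the next $s$ steps take prescribed values is at most $\pi_s=N^{-s}(4k)^{s/k+1}$. Let $\alpha_n$ be the supremum, over all pasts and all $z$, of the conditional probability of being at $z$ after $n$ further steps. The sum of two consecutive steps determines them up to order, so $\alpha_n\le2q^{-2}$ for $n\ge2$. Also $\alpha_n\le\beta_{\lfloor n/k\rfloor}$ for $n\ge k$. By Lemma \ref{lem:hk},
\begin{equation}\label{alpha}
\sum_{n\ge2}\alpha_n\le c(\delta)\,d^{-2},\qquad\sum_{n\ge0}\sqrt{\alpha_n}\le c(\delta).
\end{equation}

Let $\gamma'$ be an independent copy of $\gamma$, and write $E$ for expectation over the paths. Let $\Gamma_n,\Gamma_n'$ be their ranges up to time $n$. Consider the function of the vacant set
\[
Z_n=E\big[e^{u\capa(\Gamma_n)}1\{\Gamma_n\subseteq\cV^u\}\big].
\]
By (\ref{law}), $\IE[Z_n]=1$ and $\IE[Z_n^2]=E[\exp\{u(\capa(\Gamma_n)+\capa(\Gamma_n')-\capa(\Gamma_n\cup\Gamma_n'))\}]$. Put
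\[
J=\sum_{j\ge0}1\{\gamma_j'\in\Gamma\},\qquad W=\sum_{j\ge0}\psi(\gamma_j'),\qquad\text{where }\psi(y)=\sum_{\ell\ge1}P_y[X_\ell\in\Gamma].
\]
Subadditivity gives $\capa(\Gamma_n')\le\capa(\Gamma_n'\setminus\Gamma_n)+J$. We apply (\ref{cap2}) to $\Gamma_n$ and $\Gamma_n'\setminus\Gamma_n$, and note that $h_{\Gamma_n}\le\psi$ outside $\Gamma_n$. With H\"older's inequality we obtain
\begin{equation}\label{second}
\IE[Z_n^2]\le E[e^{uJ+2uW}]\le E[e^{wJ}]^{u/w}\,E[e^{\theta W}]^{\delta/w},\quad\text{where }\theta=2uw/\delta .
\end{equation}
We bound the last two expectations uniformly in $\gamma$, which we now fix.

Split the times $j\le n$ with $\gamma_j'\in\Gamma$ into maximal intervals. The first interval starts at $0$. Let $\ell_1,\dots,\ell_r\ge1$ be their cardinalities, and $n_1,\dots,n_{r-1}\ge2$ the distances between successive intervals. By (\ref{induced}), during each interval $\gamma'$ follows $\gamma$ in one of two directions. Conditioning successively, we see that a given pattern has probability at most $\prod_i2\pi_{\ell_i-1}\prod_ik\alpha_{n_i}$. Summing over patterns and letting $n\to\infty$ gives $E[e^{wJ}\mid\gamma]\le\sum_{r\ge1}S^rT^{r-1}$, where by the choice of $k$ and (\ref{alpha}),
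\[
S=\sum_{\ell\ge1}2e^{w\ell}\pi_{\ell-1}\le16kd\sum_{s\ge0}e^{-s\delta/2}\le c(\delta)\,d,\qquad T=k\sum_{n\ge2}\alpha_n\le c(\delta)\,d^{-2}.
\]
The series converges for $d\ge c(\delta)$.

We turn to $W$. Let $\cF_i=\sigma(\gamma'_0,\dots,\gamma'_i)$. The height of $\gamma'_{i+n}$ is deterministic. A walk of $\ell$ steps started there can therefore only end in $\Gamma$ at one of at most $k(2\ell+1)$ fixed points. Given $\cF_i$, each of them has probability at most $\min(\alpha_n,p_\ell)$. By (\ref{alpha}) and Lemma \ref{lem:hk},
\[
E\Big[\sum_{n\ge0}\psi(\gamma'_{i+n})\Bigm|\cF_i,\gamma\Big]\le\chi:=k\sum_{n\ge0}\sum_{\ell\ge1}(2\ell+1)\sqrt{\alpha_np_\ell}\le c(\delta)\,d^{-1/2}.
\]
Ordering the times in $W^r$ and conditioning successively, as in Khas'minskii's lemma, gives $E[W^r\mid\gamma]\le r!\,\chi^r$. For $d\ge c(\delta)$ we have $\theta\chi\le\frac12$, and hence $E[e^{\theta W}\mid\gamma]\le2$.

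Thus (\ref{second}) is bounded in $n$, and $\IP[Z_n>0]\ge1/\IE[Z_n^2]$ is bounded away from $0$. When $Z_n>0$, there is a vacant self-avoiding path of length $n$ starting at $0$. So $0$ lies in an infinite component of $\cV^u$ with positive probability.
\end{proof}

\begin{theorem}\label{thm:dim}
On $\IZ^d$, $\ \lim_{d\to\infty}\big(u_*-\log(2d)\big)=0$.
\end{theorem}

\begin{proof}
Only the upper bound remains. By Lemma \ref{lem:hk}, for finite non-empty $A$ and any $x$,
\[
\sum_{y\in A}g(x,y)\le1+\sum_{\ell\ge1}\min(1,|A|p_\ell)\le\min\big(1+c|A|/d,\ c|A|^{1/2}\big).
\]
By (\ref{cap1}), $v(t)\le c\,t^2$, and Proposition \ref{prop:high} applies with $t_0=n/(1+cn/d)$. We choose $n=\lfloor\sqrt d\rfloor$, $\ve=1/d$ and $\Delta=2d$. The series in (\ref{upper}) is then at most $c\log d$, and we obtain $u_*\le\log(2d)+c\,d^{-1/2}\log d$.
\end{proof}

\begin{remark}
Since $g(0,0)=1+O(1/d)$, Theorem \ref{thm:dim} is equivalent to $2d\,\IP[0\in\cV^{u_*}]\to1$. The explicit formula of \cite{Te09} for the $2d$-regular tree suggests that $u_*-\log(2d)$ has order $d^{-1}\log d$. The estimates above do not reach this precision. \hfill$\square$
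\end{remark}

\end{document}
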